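\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\bU}{\overline{U}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\jv}{\langle v\rangle}

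\begin{document}
\title[The Boltzmann equation through shock formation]{Compressible Euler limit for the Boltzmann equation through shock formation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical derivations of the compressible Euler equations from the Boltzmann equation stop before the first singularity of the Euler flow. In this paper we reach and cross the singular time. We consider an Euler flow on the three-dimensional torus, with no symmetry or smallness, whose first singularity is a nondegenerate shock point. For hard spheres with Knudsen number $\eps$, we show that the Boltzmann solution with the corresponding local Maxwellian data exists until any fixed multiple of $\eps^{1/2}$ after the singular time. Up to and including that time it converges uniformly to the Euler Maxwellian, at the optimal rate $\eps^{1/4}$. Near the singular point it is described by a universal solution of the viscous Burgers equation, out of which the weak shock layer emerges. The same results hold for the vanishing dissipation limit of the compressible Navier-Stokes equations. The proof uses a Chapman-Enskog expansion around a viscous local Maxwellian. Its main step is an almost sharp estimate, uniform in $\eps$, for the linearized Navier-Stokes equations in a norm that is $L^2$ across the front and $L^\infty$ along it.
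\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
Smooth flows of an ideal gas steepen into shocks, and the Hilbert expansion that links them to kinetic theory breaks down when this happens. We ask what the Boltzmann solution does at that moment. The equation is
\begin{equation}\label{BE}
\sT F:=\pa_tF+v\cdot\na_xF=\frac1\eps Q(F,F),\qquad x\in\T^3,\quad v\in\R^3,
\end{equation}
where $F(t,x,v)\ge0$ is the distribution function and $\eps>0$ is the Knudsen number. We write the hard sphere collision operator in the symmetric form
\[
Q(f,g)=Q^+(f,g)-\tfrac12\big(f\nu[g]+g\nu[f]\big),\qquad \nu[f]=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,
\]
\[
Q^+(f,g)=\int_{\R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
with $d\sigma$ the uniform probability measure. A state is a vector $U=(\rho,u,\theta)\in\R_+\times\R^3\times\R_+$, and its Maxwellian is
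\[
M[U]=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-\frac{|v-u|^2}{2\theta}}.
\]
The singularity will be placed at $t=0$, so the data are given at a negative time:
\begin{equation}\label{ID}
F(-T,x,v)=M[U_0(x)](v).
\end{equation}

\subsection{Fluid equations and shock formation}
The Chapman-Enskog expansion of \eqref{BE} gives, at first order, the compressible Navier-Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\na\cdot(\rho u)=0,\\
&\rho(\pa_tu+u\cdot\na u)+\na(\rho\theta)=\eps\na\cdot[\mu(\theta)\mathsf s(u)],\\
&\tfrac32\rho(\pa_t\theta+u\cdot\na\theta)+\rho\theta\na\cdot u
=\eps\na\cdot[\kappa(\theta)\na\theta]+\tfrac\eps2\mu(\theta)|\mathsf s(u)|^2.
\end{aligned}\right.
\end{equation}
Here $\mathsf s(u)=\na u+(\na u)^T-\frac23(\na\cdot u)I$, and $\mu,\kappa$ are smooth and positive. Setting $\eps=0$ gives the Euler equations, which we abbreviate as
\begin{equation}\label{Eu}
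\CE(U):=\pa_tU+\sum_{j=1}^3A_j(U)\pa_jU=0.
\end{equation}
The matrices $SA_j$ are symmetric for $S(U)=\mathrm{diag}(\theta/\rho,\rho I,3\rho/(2\theta))$. For $\bn\ne0$, the largest and the smallest eigenvalue of $A_\bn=\sum\bn_jA_j$ are $u\cdot\bn\pm|\bn|\sqrt{5\theta/3}$. They are simple, and we call them acoustic.

Write $x=(x_1,y)$ with $y\in\T^2$. The following notion is Alinhac's geometric blow-up of cusp type \cite{Al1,Al2}.

\begin{definition}\label{def}
A continuous state-valued function $U$ on $[-T,0]\times\T^3$ is an Euler flow with a nondegenerate first shock if it is $C^\infty$ and solves \eqref{Eu} away from the point $(t,x)=(0,0)$, and if near this point, for $t\le0$,
\[
U(t,\phi(t,\xi,y),y)=\bU(t,\xi,y).
\]
Here $\phi$ and $\bU$ are $C^\infty$ near $(t,\xi,y)=0$, and at that point
\[
\phi=\phi_\xi=0,\quad \na_{\xi,y}\phi_\xi=0,\quad \na^2_{\xi,y}\phi_\xi>0,\quad \phi_{t\xi}<0,\quad \bU_\xi\ne0,
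\]
and $\phi_t$ is an acoustic eigenvalue of $A_\bn(\bU)$ with $\bn=(1,-\na_y\phi)$.
\end{definition}

Thus $U$ stays bounded, while $\na U$ blows up like $1/|t|$ as the acoustic characteristics focus at one point. After a substitution $\xi\mapsto c\xi+b\cdot y$ with $c>0$, we may assume
\begin{equation}\label{nf}
\phi_\xi=-t+3a\xi^2+q(y)+O_3,
\end{equation}
where $a>0$ and $q$ is a positive definite quadratic form. The symbol $O_p$ denotes a smooth function whose Taylor series at $0$ has only monomials of weight at least $p$, when $t,\xi,y$ are given the weights $2,1,1$. We set
\[
U_*=(\rho_*,u_*,\theta_*)=\bU(0),\quad r=\bU_\xi(0),\quad \bn_*=(1,-\na_y\phi(0)),\quad z=x_1-\phi(t,0,y).
\]
The diffusivity of sound at the singular point, and the universal profile, are
\begin{equation}\label{Z}
\delta=\frac{|\bn_*|^2}{2\rho_*}\Big(\frac43\mu(\theta_*)+\frac4{15}\kappa(\theta_*)\Big),\qquad
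Z(s,z)=2\delta\,\pa_z\log\int_\R\exp\Big(\frac{z\xi+\frac12s\xi^2-\frac14a\xi^4}{2\delta}\Big)d\xi .
\end{equation}
By the Hopf-Cole formula, $Z$ is a smooth solution of $Z_s-ZZ_z=\delta Z_{zz}$ on $\R^2$.

\subsection{Main results}
Let $\|g\|_{k,p}=\int_{\R^3}\jv^k\|g(\cdot,v)\|_{L^p(\T^3)}dv$, where $\jv=(1+|v|^2)^{1/2}$.

\begin{theorem}\label{mr}
Let $U$ be an Euler flow with a nondegenerate first shock, and let $U_0=U(-T)$. Fix $K\ge1$, $k\ge3$ and $0<\eta<1/8$. There are $\eps_0,c,C>0$ such that, for $0<\eps\le\eps_0$, the problem \eqref{BE}, \eqref{ID} has a unique solution $F\ge0$ on $[-T,K\eps^{1/2}]$ with $\sup_t\|F(t)\|_{k,\infty}<\infty$. It has the following properties.

\smallskip
\noindent{\rm(i)} For $-T\le t\le0$,
\begin{equation}\label{rate1}
\|F(t)-M[U(t)]\|_{k,\infty}\le \frac{C\eps}{(|t|+\eps^{1/2})^{3/2}}+\frac{C\eps^{1-\eta}}{(|t|+\eps^{1/2})^{5/4}}.
\end{equation}
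Moreover,
\begin{equation}\label{rate2}
c\eps^{1/4}\le\|F(0)-M[U(0)]\|_{k,\infty}\le\sup_{-T\le t\le0}\|F(t)-M[U(t)]\|_{k,\infty}\le C\eps^{1/4}.
\end{equation}

\noindent{\rm(ii)} In the window $|t|\le K\eps^{1/2}$, $|z|\le K\eps^{3/4}$, $|y|\le K\eps^{1/4}$,
\begin{equation}\label{win}
\int_{\R^3}\jv^k\big|F-M[U^{\rm in}]\big|\,dv\le C\eps^{3/8-\eta},
\end{equation}
where
\[
U^{\rm in}=U_*+y\cdot\na_y\bU(0)+\eps^{1/4}Z\Big(\frac{t-q(y)}{\eps^{1/2}},\frac z{\eps^{3/4}}\Big)r .
\]
\end{theorem}

\begin{theorem}\label{mr2}
Let $U,K,\eta$ be as above, and let $\mu,\kappa$ be any smooth positive functions. For small $\eps$, the solution $V$ of \eqref{NS} with $V(-T)=U_0$ is smooth on $[-T,K\eps^{1/2}]$. It satisfies \eqref{rate1} and \eqref{rate2} with $\|V-U\|_{L^\infty_x}$ in place of $\|F-M[U]\|_{k,\infty}$, and $|V-U^{\rm in}|\le C\eps^{3/8-\eta}$ in the window.
\end{theorem}

\begin{remark}
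Part (ii) describes the birth of the shock layer. As $s\to-\infty$, $Z$ approaches the root of $a\zeta^3-s\zeta=z$, which is the steepening Euler wave. In the other direction, replacing $\xi$ by $b\xi$ in \eqref{Z} and using Laplace's method gives
\[
b^{-1}Z(ab^2,z/b)\to\tanh\big(z/(2\delta)\big)\qquad(b\to\infty),
\]
locally uniformly in $z$. Hence, where $t-q(y)$ is a large multiple of $\eps^{1/2}$, the solution contains the layer $b\tanh(bz/(2\delta\eps))\,r$ with $b=\sqrt{(t-q(y))/a}$. This is Taylor's profile \cite{Ta}, the leading term of the weak Boltzmann shock \cite{CN}. Its position, strength and width are determined by the Euler flow and by $\delta$.
\end{remark}

\begin{remark}
We make no claim for times of order one after the singularity, and the exponent $3/8$ is probably not optimal. The Euler flow is an input of the theorems. Lemma \ref{ex} constructs three-dimensional flows satisfying Definition \ref{def}. The stability theorems for shock formation quoted below are stated with finitely many derivatives, and we have not counted how many our proof uses. The proof also applies to flows depending on one or two space variables, by deleting the missing components of $y$. This covers plane simple waves of any amplitude that break nondegenerately at one point.
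\end{remark}

\subsection{Literature}
The compressible Euler limit was proved by Nishida \cite{Ni} and Ukai and Asano \cite{UA} for analytic data, and by Caflisch \cite{Ca} by a truncated Hilbert expansion. Lachowicz \cite{La} included the initial layer, and Guo, Jang and Jiang \cite{GJJ} gave an $L^2$-$L^\infty$ proof. These results hold on closed time intervals on which the Euler flow is smooth. Duan and Liu \cite{DL} compared the Boltzmann solution with the $\eps$-dependent solution of \eqref{NS} instead. They obtained an approximation for all time in bounded domains, for data within $O(\eps)$ of a constant state.

For weak planar shocks that are present from the start, the Euler limit was obtained by Yu \cite{Yu}, by Huang, Wang, Wang and Yang \cite{HWWY}, and recently by Choe, Kang and Kim \cite{CKK}. The introduction of \cite{CKK} records as largely open the problem of passing through the time of shock formation and connecting the smooth limit with the emerging Boltzmann shock layer. Theorem \ref{mr} does this for a nondegenerate first shock.

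For inviscid shock formation in several dimensions we refer to Alinhac \cite{Al1,Al2}, Christodoulou \cite{Ch}, Luk and Speck \cite{LS}, Buckmaster, Shkoller and Vicol \cite{BSV}, and Abbrescia and Speck \cite{AS}. The effect of a small viscosity has been understood in one dimension. Il'in \cite{Il} found the profile \eqref{Z} for scalar laws, and Dubrovin and Elaeva \cite{DE} conjectured its universality for more general viscous perturbations. Chaturvedi and Graham \cite{CG} obtained sharp rates for the Burgers equation up to the singular time. The work closest to ours is that of Anderson, Chaturvedi and Graham \cite{ACG}, who treated one-dimensional viscous systems by matched expansions. We know of no earlier result of this kind for the Boltzmann equation, or for the Navier-Stokes equations in several dimensions without symmetry.

\subsection{Strategy of the proof}
We take from \cite{DL} the following idea. The background Maxwellian should be built on the viscous flow, and that flow should be estimated uniformly in $\eps$ in norms that weight normal and tangential derivatives differently. In \cite{DL} the distinguished surface is a wall. Here it is the front $z=0$. Throughout,
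\[
-T\le t\le K\eps^{1/2},\qquad \tau=(K+1)\eps^{1/2}-t,\qquad\text{so that}\quad \eps^{1/2}\le\tau\sim|t|+\eps^{1/2}.
\]

\noindent{\it Part I. The viscous flow.}
We keep the function $\bU$ and regularize only its argument $\xi$, by means of $Z$. This gives an approximate solution $U^a$ of \eqref{NS}. Its error is $O(\eps)$ at early times, while the profile in the window has $L^2_z$ norm of order $\eps^{5/8}$. So the linearized flow must amplify $L^2_z$ norms by less than $\tau^{-3/4}$. A weight of the kind used by Goodman \cite{Go} for viscous shocks damps all characteristic families except the one that focuses, and yields the factor $\tau^{-1/2-\eta}$.

In three dimensions an $L^2$ bound is not enough, because the error might concentrate near $y=0$. We therefore repeat the estimate on each line $y=\text{const}$. This loses tangential derivatives. However, a tangential derivative costs only $\tau^{-3/4}$, against $\tau^{-3/2}$ for a normal one, and $\tau^{-3/4}$ is integrable in time. The loss is then recovered by interpolation with high $L^2$ norms, as in the inviscid analysis of \cite{BSV}. With this linear theory, each step of an iteration improves the residual by almost $\eps^{1/8}$, and no matched expansion is needed.

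\smallskip
\noindent{\it Part II. The kinetic remainder.}
The Chapman-Enskog expansion and an initial layer turn the viscous flow into an approximate solution of \eqref{BE} of arbitrary order. Since $\int\tau^{-1}dt=O(|\log\eps|)$, the remainder is amplified only by a fixed power of $\eps^{-1}$. We prove this with Caflisch's decomposition \cite{Ca}, in spaces with polynomial weights as in \cite{GMM}. No restriction on the temperature variation arises.

\subsection{Organization of the paper}
Section \ref{s2} constructs $U^a$. Sections \ref{s3} and \ref{s4} contain the linear estimates. Section \ref{s5} builds approximations of high order, and Section \ref{s6} proves the two theorems. The appendix contains the estimates on $Q$ and the construction of examples.

\medskip
\noindent{\it Notations.}
\begin{itemize}
\item Constants may depend on $U$ and $K$ but not on $\eps$, which is always small. We fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $w\in\R^5$, $w^\sharp$ denotes the velocity and temperature components. We put $A'=(A_2,A_3)$.
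\item Let $\psi(t,y)$ be a smooth real function on $\R\times\T^2$ equal to $\phi(t,0,y)$ near $0$. Then $(t,z,y)$, with $z=x_1-\psi$, are global coordinates. In Sections \ref{s2}--\ref{s4} derivatives refer to these coordinates. Thus
\[
\CE(V)=\pa_tV+\tA(t,y,V)\pa_zV+A'(V)\cdot\na_yV,\qquad \tA=A_1-\na_y\psi\cdot A'-\psi_t .
\]
\item For $\al=(\al_0,\al_1,\al')$ we write
\[
\pa^\al=\pa_t^{\al_0}\pa_z^{\al_1}\pa_y^{\al'},\qquad D^\al=\tau^{\frac32(\al_0+\al_1)+\frac34|\al'|}\pa^\al .
\]
We call $\al$ spatial if $\al_0=0$. At a fixed time, $\|\cdot\|_2$ is the norm of $L^2(\T^3)$ and $\|\cdot\|_*$ is the norm of $L^\infty_yL^2_z$.
\item A family of smooth functions $g=g^\eps$ belongs to $\CX$ if $\sup_t\|D^\al g\|_*\le C_{\al,\eta}\eps^{-\eta}$ for every $\al$ and every $\eta>0$. The class $\CB$ is defined in the same way with the $L^\infty$ norm. Leibniz' rule and Agmon's inequality in $z$ give
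\begin{equation}\label{alg}
\CB\cdot\CB\subset\CB,\qquad \CB\cdot\CX\subset\CX,\qquad \CB\subset\CX\subset\tau^{-3/4}\CB .
\end{equation}
\item We put $\beta(t)=\tau^{-7/8}+\eps^{1/2}\tau^{-2}$. Its integral over $[-T,K\eps^{1/2}]$ is bounded uniformly in $\eps$.
\end{itemize}

\section{Approximate solutions of the compressible Navier-Stokes equations}\label{s2}

By a differential polynomial of order $n$ in $V$ we mean a finite sum of products of derivatives of $V$ in the original variables $(t,x)$, with $n$ derivatives in each product, and with coefficients smooth in $V$. We consider operators
\begin{equation}\label{N}
\CN(V)=\CE(V)+\sum_{n=1}^N\eps^n\mathcal P_{n+1}(V),
\end{equation}
where $\mathcal P_n$ is a differential polynomial of order $n$, and $\CE+\eps\mathcal P_2=0$ is the system \eqref{NS}. The second order part of $\mathcal P_2$ is $-\sum\tB_{ij}(t,y,V)\pa_i\pa_jV$, where $(\pa_1,\pa_2,\pa_3)=(\pa_z,\na_y)$. After multiplication by $S$, it is the principal part of
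\[
-\big(0,\ \mu\Delta_xu+\tfrac\mu3\na_x\na_x\cdot u,\ \tfrac\kappa\theta\Delta_x\theta\big).
\]
So the matrices $\tB_{ij}$ have zero density row and column, and they can be chosen so that
\begin{equation}\label{ell}
\sum_{i,j}S\tB_{ij}W_j\cdot W_i\ge c\sum_i|W_i^\sharp|^2,\qquad W_1,W_2,W_3\in\R^5.
\end{equation}

Let
\[
d=(t^6+z^4+|y|^{12})^{1/12},\qquad d_\eps=\min(d,d_0)+\eps^{1/4},
\]
where $d_0>0$ is small and fixed. Then $\tau^{1/2}+|z|^{1/3}\le Cd_\eps$. We write $g\in\Si^p$ on a region if
\[
|\pa^\al g|\le C_\al d_\eps^{\,p-2\al_0-3\al_1-|\al'|}\quad\text{for all }\al
\]
there. We have $\Si^p\Si^{p'}\subset\Si^{p+p'}$ and $\eps\Si^p\subset\Si^{p+4}$. If $m\in\Si^1$, then $O_p(t,m,y)\in\Si^p$.

\begin{proposition}\label{Ua}
There are a smooth function $U^a$, with values in a fixed compact set of states, and a scalar $\ga\in\Si^{-2}$, such that $U^a=U$ for $t\le-T/2$ and
\begin{gather}
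U^a-U_*\in\Si^1,\qquad \pa_zU^a-\ga r\in\Si^{-1},\qquad 0\le\ga\le\tau^{-1}+C\beta,\label{Ua1}\\
|U^a-U|\le C\eps\tau^{-3/2}\ \text{ for }t\le0,\qquad |U^a-U^{\rm in}|\le C\eps^{1/2}\ \text{ in the window},\label{Ua2}\\
\CN(U^a)\in\eps\Si^{-4}\subset\eps\tau^{-3/2}\CX .\label{Ua3}
\end{gather}
The function $U^a$ does not depend on $N$ or on the $\mathcal P_n$ with $n\ge3$.
\end{proposition}

\begin{proof}
{\it Step 1. The Euler equations in the variables $(t,\xi,y)$.}
Put $X=\phi-\psi$. By \eqref{nf},
\begin{equation}\label{X}
X=a\xi^3+(q(y)-t)\xi+O_4 .
\end{equation}
With $H=\bU_t+A'(\bU)\cdot\na_y\bU$, the chain rule turns \eqref{Eu} into
\begin{equation}\label{bu}
X_\xi H+\big(\tA-X_t-\na_yX\cdot A'\big)\bU_\xi=0,\qquad t\le0 .
\end{equation}
Let a subscript $*$ denote evaluation at $(t,y,V)=(0,0,U_*)$, and let $\dot A[w]$ be the derivative of $\tA$ with respect to $V$ there, in the direction $w$. Evaluating \eqref{bu} and its $\xi$-derivative at the origin gives $\tA_*r=0$ and $\dot A[r]r+r+\tA_*\bU_{\xi\xi}(0)=0$. Since $S_*\tA_*$ is symmetric,
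\begin{equation}\label{gnl}
\tA_*r=0,\qquad S_*\dot A[r]r\cdot r=-S_*r\cdot r .
\end{equation}
The eigenvalue is acoustic, so $S_*\tA_*$ is semidefinite with kernel $\R r$. The vector $r$ is a multiple of $(\rho_*/c_*,\pm\bn_*/|\bn_*|,2\theta_*/(3c_*))$, where $c_*^2=5\theta_*/3$. On the latter vector the quadratic forms $S_*$ and $S_*\tB_{11*}$ equal $2\rho_*$ and $|\bn_*|^2(\frac43\mu+\frac4{15}\kappa)$. Hence $S_*(\tB_{11*}-\delta)r\cdot r=0$, and there is $r_1\in\R^5$ with
\begin{equation}\label{r1}
\tA_*r_1=(\tB_{11*}-\delta)r .
\end{equation}

{\it Step 2. Three scalar functions.}
On the compact set $\{d=1,\ t\le0\}$, the equation $a\zeta^3+(q(y)-t)\zeta=z$ has exactly one real root $\zeta$, and this root is simple. By continuity and homogeneity, the same holds in a cone $\Gamma=\{t\le c_0d^2,\ d>0\}$ with $0<c_0\le1$. There $\zeta_t=\zeta\zeta_z$. Let $K_1^2=K/c_0$. Since $t\le K\eps^{1/2}$, the region
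\[
\Omega=\{K_1\eps^{1/4}\le d\le4d_0\}
\]
lies in $\Gamma$. The function $\lambda^{-3}X(\lambda^2t,\lambda\xi,\lambda y)$ is smooth up to $\lambda=0$, where it is the cubic in \eqref{X}. The implicit function theorem near $\Gamma\cap\{d=1\}$ therefore gives, for small $d_0$, a solution $\Xi(t,z,y)$ of $X(t,\Xi,y)=z$ on $\Gamma\cap\{d\le4d_0\}$, with $|\Xi-\zeta|\le Cd^2$ and
\begin{equation}\label{Xi}
\zeta\in\Si^1,\qquad \Xi-\zeta\in\Si^2\qquad\text{on }\Omega.
\end{equation}
For $t\le0$ we have $U=\bU(t,\Xi,y)$. We use this formula for $t>0$ on $\Omega\cap\{d\le3d_0\}$, and extend $U$ smoothly to small $t>0$ in the region $d\ge3d_0$. The errors in \eqref{bu}, and in \eqref{Eu} for $d\ge d_0$, are smooth and vanish for $t\le0$. For $t\le K\eps^{1/2}$ they are $O(\eps^\infty)$ with all derivatives, and we omit them below.

Next let
\[
\zeta^\eps=\eps^{1/4}Z\big(\eps^{-1/2}(t-q(y)),\eps^{-3/4}z\big),\qquad\text{so that}\quad \zeta^\eps_t-\zeta^\eps\zeta^\eps_z=\delta\eps\zeta^\eps_{zz}.
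\]
This is the mean of $\xi$ for the probability density proportional to
\[
\exp\Big(\frac{z\xi+\frac12(t-q)\xi^2-\frac14a\xi^4}{2\delta\eps}\Big).
\]
Near $\Gamma\cap\{d=1\}$ the exponent has a unique, nondegenerate maximum, at $\xi=\zeta$. Laplace's method gives $\zeta^\eps-\zeta=O(\eps)$ there with all derivatives, for $0<\eps\le1$. We also have $\zeta^\eps(\lambda^2t,\lambda^3z,\lambda y)=\lambda\zeta^{\eps/\lambda^4}(t,z,y)$. Using this scaling, and the smoothness of $Z$ for $d\le K_1\eps^{1/4}$, we obtain
\begin{equation}\label{ze}
\zeta^\eps-\zeta\in\eps\Si^{-3}\ \text{ on }\Omega,\qquad \zeta^\eps\in\Si^1\ \text{ on }\{d\le4d_0\}.
\end{equation}
Finally, $\zeta^\eps_z=\mathrm{Var}(\xi)/(2\delta\eps)\ge0$. An integration by parts gives
\[
2\delta\eps=\mathrm{Cov}\big(\xi,\ a\xi^3+(q-t)\xi\big)\ge(q-t)\mathrm{Var}(\xi).
\]
Hence $\zeta^\eps_z\le1/|t|$ for $t<0$.

{\it Step 3. Definition of $U^a$.}
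For $d\le3d_0$ put
\[
m=\Xi+\chi\Big(\frac d{d_0}\Big)(\zeta^\eps-\zeta)-\chi\Big(\frac d{K_1\eps^{1/4}}\Big)(\Xi-\zeta),
\]
which is to be read as $m=\zeta^\eps$ for $d\le K_1\eps^{1/4}$. Define
\[
\ga=\chi(d/d_0)\zeta^\eps_z,\qquad U^a=\bU(t,m,y)+\eps\ga r_1 .
\]
For $d\ge2d_0$ these formulas give $\ga=0$ and $U^a=U$, and we extend them accordingly. By \eqref{Xi} and \eqref{ze}, $m\in\Si^1$ and $m-\zeta^\eps\in\Si^2$. Also $\eps\ga\in\eps\Si^{-2}\subset\Si^2$, and $|m-\Xi|\le C\eps d_\eps^{-3}$ for $t\le0$. This proves \eqref{Ua2} and the first two claims in \eqref{Ua1}. For $t\le-\eps^{1/2}$ we have $\ga\le1/|t|\le\tau^{-1}+C\eps^{1/2}\tau^{-2}$. For $t\ge-\eps^{1/2}$ we have $\ga\le C\eps^{-1/2}\le C\eps^{1/2}\tau^{-2}$. So \eqref{Ua1} holds.

{\it Step 4. The residual.}
For $d\ge d_0$, $U^a-U=O(\eps)$ with all derivatives, so $\CN(U^a)\in\eps\Si^{-4}$ there. Let $d\le d_0$. By \eqref{bu},
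\begin{equation}\label{res}
\CE\big(\bU(t,m,y)\big)=(1-X_\xi m_z)H+(\na_ym+m_z\na_yX)\cdot A'\bU_\xi+(m_t+X_tm_z)\bU_\xi,
\end{equation}
where all functions of $\xi$ are evaluated at $\xi=m$. By \eqref{X}, the functions $X_\xi$, $\na_yX$ and $X_t+\xi$ are $O_2$. We claim that the first two brackets in \eqref{res} belong to $\eps\Si^{-4}$, and that the third belongs to $\delta\eps\zeta^\eps_{zz}+\eps\Si^{-4}$.

For $d\le2K_1\eps^{1/4}$ we have $\eps\Si^{-4}=\Si^0$. The claim then follows from $m-\zeta^\eps\in\Si^2$ and the equation for $\zeta^\eps$. For $2K_1\eps^{1/4}\le d\le d_0$ we have $m=\Xi+e$, with $e=\zeta^\eps-\zeta\in\eps\Si^{-3}$. All three brackets vanish if $m$ is replaced by $\Xi$. Moreover $\na_ye\in\eps\Si^{-4}$, and
\[
O_2(t,m,y)m_z-O_2(t,\Xi,y)\Xi_z\in\eps\Si^{-4}.
\]
This settles the first two brackets. Modulo $\eps\Si^{-4}$, the third is $e_t-\pa_z(\Xi e+e^2/2)$. By \eqref{Xi} we may replace $\Xi$ by $\zeta$ here, and the result is exactly $\delta\eps\zeta^\eps_{zz}$. The claim is proved.

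Now $\bU_\xi-r$, $\tA-\tA_*$ and $\tB_{11}-\tB_{11*}$ belong to $\Si^1$. Therefore, modulo $\eps\Si^{-4}$,
\[
\CE(U^a)=\eps\ga_z(\delta r+\tA_*r_1),\qquad \eps\mathcal P_2(U^a)=-\eps\ga_z\tB_{11*}r .
\]
These cancel by \eqref{r1}. For $n\ge2$, $\eps^n\mathcal P_{n+1}(U^a)\in\eps^n\Si^{-2-3n}\subset\eps\Si^{-4}$. The last inclusion in \eqref{Ua3} follows from $\|d_\eps^{-4}\|_*\le C\tau^{-5/4}$.
\end{proof}

\section{$L^2$ estimates}\label{s3}

In this section and the next we study the linear problem
\begin{equation}\label{lin}
\CL w:=\pa_tw+\tA\pa_zw+A'\cdot\na_yw+Ew-\eps\sum_{i,j}\tB_{ij}\pa_i\pa_jw=g,\qquad w(-T)=0 .
\end{equation}
The coefficients, and also $S$, are evaluated at $U^a$, and
\[
Ew=(w\cdot\na_V\tA)\pa_zU^a+(w\cdot\na_VA')\cdot\na_yU^a .
\]
This is a linear symmetrizable hyperbolic-parabolic system with smooth coefficients, so it has a unique smooth solution for smooth $g$. If $h$ is a smooth function of $(t,y,U^a)$, then \eqref{Ua1} gives, for spatial $\al$,
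\begin{equation}\label{coef}
|D^\al h|\le C\tau^{\frac12+\frac14|\al'|}\ \ (\al\ne0),\qquad |\pa_th|\le C\tau^{-1/2},\qquad |D^\al E|\le C\tau^{-1}.
\end{equation}
We begin with an inequality on a single line $y=\text{const}$. Put
\[
\CL_j=\pa_t+\tA\pa_z+E+j(\pa_z\tA).
\]

\begin{lemma}\label{wt}
Let $n\ge0$ and $\eta>0$. There is a smooth positive function $\omega$ of $U^a$ such that, for $0\le j\le n$, every $y$ and every smooth $W$,
\[
\frac d{dt}\int_\T\omega SW\cdot W\,dz\le\Big(\frac{1+2j+2\eta}\tau+C\beta\Big)\int_\T\omega SW\cdot W\,dz+2\int_\T\omega S\CL_jW\cdot W\,dz .
\]
\end{lemma}

\begin{proof}
Choose $\ell\in\R^5$ with $\ell\cdot r=1$, and let $\omega=\exp(\Lambda\ell\cdot U^a)$. The sign of $\Lambda\in\R$ is chosen so that $\Lambda S_*\tA_*\le0$. After an integration by parts, the left side of the inequality minus its last term equals
\[
\int_\T\big[\pa_t(\omega S)+\pa_z(\omega S\tA)-2\omega SE-2j\omega S\pa_z\tA\big]W\cdot W\,dz .
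\]
By \eqref{Ua1}, we can replace $\pa_zU^a$ by $\ga r$, and then evaluate the matrices that multiply $\ga$ at the singular point. Each step makes an error $O(d_\eps^{-1})=O(\tau^{-1/2})$. The terms without $\pa_zU^a$ are $O(\tau^{-1/2})$ too. So the integrand is $\omega\ga\,\mathcal Q_j(W)+O(\beta)|W|^2$, where
\[
\mathcal Q_j(W)=\Lambda S_*\tA_*W\cdot W+\Big((r\cdot\na_VS)_*\tA_*W+(1-2j)S_*\dot A[r]W-2S_*\dot A[W]r\Big)\cdot W .
\]
By \eqref{gnl}, $\mathcal Q_j(r)=(1+2j)S_*r\cdot r$. The first term of $\mathcal Q_j$ is nonpositive and vanishes only on $\R r$. Hence, for $|\Lambda|$ large,
\[
\mathcal Q_j(W)\le(1+2j+2\eta)S_*W\cdot W\qquad\text{for all }W\in\R^5,\ 0\le j\le n .
\]
It remains to use $\ga|S-S_*|\le C\beta$ and $0\le\ga\le\tau^{-1}+C\beta$.
\end{proof}

\begin{lemma}\label{l2}
Let $g\in\tau^{-3/2}\CX$. For every spatial $\al$ and every $\eta>0$, the solution of \eqref{lin} satisfies
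\[
\|D^\al w(t)\|_2\le C_{\al,\eta}\,\eps^{-\eta}\tau^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $|\al|=n$ and $W=D^\al w$. Write $D^nw$ for the collection of all $D^\al w$ with $\al$ spatial of order $n$. Since $\pa_t\tau=-1$,
\begin{equation}\label{com}
\CL_{\al_1}W+\frac{6\al_1+3|\al'|}{4\tau}W+A'\cdot\na_yW-\eps\sum\tB_{ij}\pa_i\pa_jW=D^\al g+\mathcal C_\al .
\end{equation}
The commutator in which exactly one derivative $\pa_z$ falls on $\tA$ is contained in $\CL_{\al_1}$. We bound the others by \eqref{coef}.
\begin{itemize}
\item Exactly one derivative $\pa_y$ on $\tA$ gives $C\tau^{3/4-3/2}|D^nw|$.
\item Two or more derivatives on $\tA$, or at least one on $E$, give $C\tau^{-1}\sum_{i<n}|D^iw|$.
\item Derivatives on $A'$ give $C\tau^{1/2-3/4}\sum_{i\le n}|D^iw|$.
\item Exactly one derivative on $\tB_{ij}$ gives $C\eps\tau^{-1}|\na D^nw^\sharp|$. Two or more give $C\eps\tau^{-5/2}\sum_{i\le n}|D^iw|$, and $\eps\tau^{-5/2}\le\tau^{-1/2}$.
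\end{itemize}
Therefore
\[
|\mathcal C_\al|\le C\beta|D^nw|+C\tau^{-1}\sum_{i<n}|D^iw|+C\eps\tau^{-1}|\na D^nw^\sharp| .
\]
Apply Lemma \ref{wt} with $j=\al_1$ to \eqref{com}, integrate in $y$, and sum over $|\al|=n$. The second term of \eqref{com} contributes at most $-3\al_1/\tau$ to the growth rate, which compensates the term $2\al_1/\tau$ from the lemma. The term $A'\cdot\na_yW$ contributes $C\|W\|_2^2$, because $SA'$ is symmetric and $\na_y(\omega SA')$ is bounded. By \eqref{ell}, the viscous terms and the last part of $\mathcal C_\al$ contribute at most
\[
-c\eps\|\na D^nw^\sharp\|_2^2+C\eps\tau^{-1}\|\na D^nw^\sharp\|_2\|D^nw\|_2\le C\eps\tau^{-2}\|D^nw\|_2^2 .
\]
Thus $Y_n=\tau^{1/2+\eta}\big(\sum_{|\al|=n}\int\omega SD^\al w\cdot D^\al w\big)^{1/2}$ satisfies
\[
Y_n'\le C\beta Y_n+C\tau^{-1}\sum_{i<n}Y_i+C\eps^{-\eta}\tau^{-1+\eta},\qquad Y_n(-T)=0 .
\]
Gronwall's inequality and induction give $Y_n\le C\eps^{-\eta}|\log\eps|^n$. This proves the lemma, since $\tau\ge\eps^{1/2}$ and $\eta$ is arbitrary.
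\end{proof}

\section{$L^\infty_yL^2_z$ estimates}\label{s4}

We now show that the bound of Lemma \ref{l2} holds on every line $y=\text{const}$.

\begin{lemma}\label{int}
For every spatial $\al$ and every $\eta>0$ there is $n$ such that
\[
\|D^\al w\|_*\le C\tau^{-\eta}\Big(\|w\|_*+\sum_{i\le n}\|D^iw\|_2\Big).
\]
\end{lemma}

\begin{proof}
Let $\eta'=\eta/(1+|\al|)$. Let $J$ be the Fourier multiplier with symbol $\chi(\tau^{\eta'}|(\tau^{3/2}p_z,\tau^{3/4}p_y)|)$, where $(p_z,p_y)$ is the frequency. Then $D^\al J$ is convolution with a kernel of $L^1$ norm at most $C\tau^{-\eta'|\al|}$. Hence $\|D^\al Jw\|_*\le C\tau^{-\eta}\|w\|_*$. By the embedding $H^2(\T^2)\subset L^\infty(\T^2)$ and Plancherel's theorem,
\[
\|D^\al(1-J)w\|_*\le C\tau^{-3/2}\tau^{\eta'(n-|\al|-2)}\sum_{i\le n}\|D^iw\|_2 .
\]
It suffices to take $n$ large.
\end{proof}

\begin{proposition}\label{main}
If $g\in\tau^{-3/2}\CX$, then the solution of \eqref{lin} belongs to $\tau^{-1/2}\CX$.
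\end{proposition}

\begin{proof}
Move all terms of \eqref{lin} that contain a $y$-derivative to the right side. Since $\eps\tau^{-3/2}\le1$,
\[
\big|\CL_0w-\eps\tB_{11}\pa_z^2w\big|\le|g|+C\tau^{-3/4}\sum_{i\le2}|D^iw| .
\]
By \eqref{ell} and an integration by parts in $z$,
\[
\eps\int_\T\omega S\tB_{11}\pa_z^2w\cdot w\,dz\le C\eps\tau^{-2}\int_\T|w|^2dz .
\]
Apply Lemma \ref{wt} with $j=0$, integrate in time, and take the supremum over $y$. For $Y=\tau^{1/2+\eta}\|w\|_*$ we obtain
\[
Y(t)\le C\int_{-T}^t\tau^{1/2+\eta}\Big(\|g\|_*+\tau^{-3/4}\sum_{i\le2}\|D^iw\|_*\Big).
\]
We bound the sum by Lemma \ref{int} with exponent $1/8$ and by Lemma \ref{l2}. This gives
\[
Y(t)\le C\eps^{-\eta}+C\int_{-T}^t\tau^{-7/8}Y ,
\]
so $Y\le C\eps^{-\eta}$. As $\eta$ is arbitrary, Lemmas \ref{int} and \ref{l2} now give $\|D^\al w\|_*\le C_{\al,\eta}\eps^{-\eta}\tau^{-1/2}$ for all spatial $\al$ and all $\eta>0$. Finally, by \eqref{lin}, $\tau^{3/2}(\pa_tw-g)$ is a combination of spatial derivatives $D^\al w$ with coefficients in $\CB$. The bounds on time derivatives follow by induction on $\al_0$.
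\end{proof}

\section{Approximations of high order}\label{s5}

We first improve the residual in the fluid equations.

\begin{proposition}\label{it}
Let $\CN$ be as in \eqref{N}. Suppose that $w_0\in\eps\tau^{-1/2}\CX$ and $g_*$ satisfy $\CN(U^a+w_0)-g_*\in\eps\tau^{-3/2}\CX$. For every $b>0$ there is $U^\eps$ such that
\begin{equation}\label{Ue}
\CN(U^\eps)-g_*\in\eps^b\CB,\qquad U^\eps-U^a\in\eps\tau^{-5/4}\CB\subset\eps^{1/8}\tau^{1/2}\CB .
\end{equation}
Moreover $U^\eps=U^a+w_0$ at $t=-T$, and on any initial time interval on which $\CN(U^a+w_0)=g_*$.
\end{proposition}

\begin{proof}
Let $V\in U^a+\eps\tau^{-1/2}\CX$. By \eqref{alg} and $\eps\tau^{-7/4}\le\eps^{1/8}$,
\[
V-U^a\in\eps\tau^{-5/4}\CB\subset\eps^{1/8}\tau^{1/2}\CB .
\]
So $V$ stays in a compact set of states, and its derivatives of order $n\ge1$ belong to $\tau^{1/2-3n/2}\CB$. We claim that the linearization $\CN'(V)$ satisfies
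\begin{equation}\label{dN}
\CN'(V)-\CL=\sum_\al c_\al D^\al,\qquad c_\al\in\eps^{1/8}\tau^{-1}\CB,
\end{equation}
with a finite sum. Indeed, the coefficients of $\CE'(V)-\CE'(U^a)$ lie in $\eps^{1/8}\tau^{1/2-3/2}\CB$. The terms of $\eps\mathcal P_2'(V)$ that are not in $\CL$ have coefficients in $\eps\tau^{-5/2}\CB$. For $n\ge2$, the coefficients of $\eps^n\mathcal P_{n+1}'(V)$ lie in $\eps^n\tau^{-3(n+1)/2}\CB$. The last two classes are contained in $\eps^{1/4}\tau^{-1}\CB$, because $\tau\ge\eps^{1/2}$.

Start from $V_0=U^a+w_0$. Suppose that $V_i\in U^a+\eps\tau^{-1/2}\CX$ and
\[
g_i:=\CN(V_i)-g_*\in\eps^{1+i/8}\tau^{-3/2}\CX .
\]
Solve $\CL w=-g_i$ with $w(-T)=0$, and put $V_{i+1}=V_i+w$. By Proposition \ref{main}, $w\in\eps^{1+i/8}\tau^{-1/2}\CX$. By \eqref{dN},
\[
g_{i+1}=\int_0^1\big(\CN'(V_i+\lambda w)-\CL\big)w\,d\lambda\in\eps^{1+(i+1)/8}\tau^{-3/2}\CX .
\]
Take $U^\eps=V_i$ with $i$ large. The last assertion follows from uniqueness for \eqref{lin}.
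\end{proof}

We return to the variables $(t,x)$ and to the Boltzmann equation. Let $\CY=\bigcap_kL^1(\jv^kdv)$. Call $g\in\CY$ microscopic if $\int(1,v,|v|^2)g\,dv=0$. For $M=M[V]$ let $L_Mg=-2Q(M,g)$. Let $P_0$ be the projection onto the span of the components of $\na_VM$ along the microscopic functions, and let $P_1=1-P_0$. For a smooth field of states $V(t,x)$, put $G_0[V]=M[V]$ and define microscopic functions $G_n[V]$ by
\begin{equation}\label{CE}
L_MG_{n+1}=-P_1\sT G_n+\sum_{i+j=n+1,\ i,j\ge1}Q(G_i,G_j),\qquad n\ge0 .
\end{equation}
This is the Chapman-Enskog recursion, except that time derivatives are not eliminated. By Lemma \ref{gap}, $G_n$ is a differential polynomial of order $n$ in $V$, whose coefficients are smooth functions of $V$ with values in $\CY$. For $F_N[V]=\sum_{n=0}^N\eps^nG_n[V]$ we find
\begin{equation}\label{CEres}
\sT F_N-\frac1\eps Q(F_N,F_N)=\na_VM\cdot\CN_N(V)+\eps^NP_1\sT G_N-\sum_{\substack{1\le i,j\le N\\ i+j>N}}\eps^{i+j-1}Q(G_i,G_j),
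\end{equation}
where $\CN_N$ is defined by $P_0\sT F_N=\na_VM\cdot\CN_N(V)$. Since $G_1=-L_M^{-1}P_1(v\cdot\na_xM)$ is the usual Navier-Stokes correction, $\CN_N$ has the form \eqref{N}.

\begin{proposition}\label{Fa}
For every $N\ge1$ there are $U^\eps\in U^a+\eps\tau^{-5/4}\CB$ and $F^a$ with the following properties. Put $M=M[U^\eps]$ and $\mathcal R=\sT F^a-\eps^{-1}Q(F^a,F^a)$. For every $k$, $|\al|\le2$ and $\eps\le\eps(N,k)$,
\begin{gather}
|\na_{t,x}U^\eps|+\|(\eps\pa_x)^\al\na_xM\|_{k,\infty}+\eps^{-1}\|(\eps\pa_x)^\al(F^a-M)\|_{k,\infty}\le C_k\tau^{-1},\label{Fa1}\\
\|(\eps\pa_x)^\al\mathcal R\|_{k,\infty}+\|(\eps\pa_x)^\al(F^a(-T)-M[U_0])\|_{k,\infty}\le C_{k,N}\,\eps^{N/4-1}.\label{Fa2}
\end{gather}
The constant $C_k$ does not depend on $N$.
\end{proposition}

\begin{proof}
{\it Step 1. The initial layer.}
Let $t'=t+T$ and $s=t'/\eps$. The formal solution $\sum\eps^nf_n(s,x,v)$ of \eqref{BE}, \eqref{ID} is given by $f_0=M[U_0]$ and
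\begin{equation}\label{il}
\pa_sf_n+L_{f_0}f_n=-v\cdot\na_xf_{n-1}+\sum_{i+j=n,\ i,j\ge1}Q(f_i,f_j),\qquad f_n|_{s=0}=0 .
\end{equation}
We claim that $f_n=\Pi_n+I_n$, where $\Pi_n$ is a polynomial in $s$ of degree at most $n$ and $I_n$ decays faster than every power of $s$, both with values in $C^\infty(\T^3;\CY)$. By induction, the right side of \eqref{il} is of this form, and the polynomial part of its $P_0$ component has degree at most $n-1$. We obtain $P_0f_n$ by integration in $s$. A microscopic polynomial source $h$ has the polynomial solution $\sum_i(-1)^iL_{f_0}^{-1-i}\pa_s^ih$. The rest of $P_1f_n$ decays rapidly, by Duhamel's formula and Lemma \ref{gap}. This proves the claim.

The decomposition is unique, so the $\Pi_n$ satisfy the differential equations in \eqref{il}. Hence $\Pi=\sum\eps^n\Pi_n(t'/\eps)$ is a formal power series in $(t',\eps)$, with constant term $M[U_0]$, that solves $\eps\sT\Pi=Q(\Pi,\Pi)$. Let $\widehat U$ be the formal series for which $G=\Pi-M[\widehat U]$ is microscopic. Then
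\[
L_{M[\widehat U]}G=-\eps P_1\sT(M[\widehat U]+G)+Q(G,G).
\]
As $G$ has no constant term, this equation first forces $G=0$ modulo $\eps$. It then determines $G$ modulo each power of $\eps$. Comparing with \eqref{CE}, we get
\begin{equation}\label{formal}
\Pi=\sum_{n\ge0}\eps^nG_n[\widehat U],\qquad \CN_N(\widehat U)=0\pmod{\eps^{N+1}} .
\end{equation}
In particular $\widehat U|_{\eps=0}$ solves \eqref{Eu} formally with data $U_0$, so it is the Taylor series of $U$ at $t=-T$. By Borel's lemma, there is a smooth $U_1(t,x,\eps)$, supported in $t\le-T/2$, such that $U+\eps U_1$ has the Taylor series $\widehat U$.

{\it Step 2. The fluid part.}
By \eqref{formal}, near $t=-T$ we can write $\CN_N(U+\eps U_1)=\eps^{N+1}h_1+h_2$. Here $h_1$ is smooth and supported in $t\le-T/2$, and $h_2$ is smooth and vanishes to infinite order at $t'=\eps=0$. Put
\[
w_0=\eps U_1,\qquad g_*=\eps^{N+1}h_1+\chi(\eps^{-1/2}t')h_2\in\eps^{N+1}\CB .
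\]
By \eqref{Ua3}, Proposition \ref{it} applies. It gives $U^\eps$ with $\CN_N(U^\eps)\in\eps^{N+1}\CB$, and $U^\eps=U+\eps U_1$ for $t'\le\eps^{1/2}$. By \eqref{Ua1} and \eqref{Ue},
\begin{equation}\label{dU}
|\na_{t,x}^nU^\eps|\le C_n\tau^{1/2-3n/2},\qquad n\ge1 .
\end{equation}
Because of the factor $\eps^{1/8}$ in \eqref{Ue}, $C_n$ is independent of $N$ once $\eps\le\eps(N,n)$.

{\it Step 3. The estimates.}
Let $I=\sum_{n=1}^N\eps^nI_n(t'/\eps)$ and $F^a=F_N[U^\eps]+I$. By Sobolev embedding in the parameters, a smooth $\CY$-valued function has a supremum over any compact set of parameters that belongs to $\CY$. So \eqref{dU} and $\eps\tau^{-3/2}\le\eps^{1/4}$ give
\[
\|(\eps\pa_x)^\al\eps^nG_n[U^\eps]\|_{k,\infty}\le C\eps\tau^{-1}\eps^{(n-1)/4},\qquad n\ge1.
\]
This proves \eqref{Fa1}. For small $\eps$, only the terms with $n\le1$ affect the constant. In the same way, the right side of \eqref{CEres} is $O(\eps^{N/4-1})$. The remaining part of $\mathcal R$ is
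\[
\sT I-\eps^{-1}\big(2Q(F_N[U^\eps],I)+Q(I,I)\big).
\]
For $t'\ge\eps^{1/2}$ it is $O(\eps^\infty)$. For $t'\le\eps^{1/2}$, Taylor's formula and \eqref{formal} give
\[
F_N[U^\eps]=\sum_{n=0}^N\eps^n\Pi_n(s)+O\big(\eps^{N+1}(1+s)^{N+1}\big).
\]
By \eqref{il} and the rapid decay of the $I_n$, the remaining part is then $O(\eps^N)$. At $s=0$ the same formula gives $F^a(-T)=M[U_0]+O(\eps^{N+1})$. This proves \eqref{Fa2}.
\end{proof}

\section{Existence beyond the singular time}\label{s6}

Let $M=M[U^\eps]$ be as in Proposition \ref{Fa}. The range of $U^\eps$ lies in a compact set independent of $N$ and $\eps$. So $M\le\overline M$ for a fixed Gaussian $\overline M(v)$, and $\nu[M]\ge\nu_0\jv$ with $\nu_0>0$. Write $L_M=\nu[M]-\CK_M$. By Minkowski's inequality,
\begin{equation}\label{Kb}
\|\CK_Mg\|_{L^2_x}\le\overline\CK\big(\|g\|_{L^2_x}\big),\qquad \overline\CK g:=2Q^+(\overline M,g)+\overline M\nu[g].
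\end{equation}
We may increase $k$ in Theorem \ref{mr}. We fix $k$, and then $v_0$, so large that Lemma \ref{coll} applies. Set
\[
[R]_p=\sup_t\tau^p\|R\|_{k,2}+p\int_{-T}^{K\eps^{1/2}}\tau^{p-1}\|R\|_{k+1,2}\,dt .
\]

\begin{lemma}\label{kin}
There are $p_0$ and $C$, independent of $N$, with the following property. For $p_0\le p\le\eps^{-1/2}$, the equation $\sT R+\eps^{-1}L_MR=h$ with given $R(-T)$ has a unique solution with $[R]_p<\infty$, and
\[
[R]_p\le C\Big(\big(\tau^p\|R\|_{k,2}\big)\big|_{t=-T}+\int_{-T}^{K\eps^{1/2}}\tau^p\|h\|_{k,2}\,dt\Big),
\]
whenever the right side is finite.
\end{lemma}

\begin{proof}
We seek $R=R_1+\sqrt Mf$, with $f(-T)=0$ and
\begin{align*}
\sT R_1+\eps^{-1}\big(\nu[M]-\mathbf 1_{|v|>v_0}\CK_M\big)R_1&=h-f\,\sT\sqrt M,\\
\sT f+\eps^{-1}M^{-1/2}L_M(\sqrt Mf)&=\eps^{-1}M^{-1/2}\mathbf 1_{|v|\le v_0}\CK_MR_1 .
\end{align*}
By \eqref{Fa1} and the Cauchy-Schwarz inequality in $v$, $\|f\,\sT\sqrt M\|_{k,2}\le C\tau^{-1}\|f\|_{L^2_{x,v}}$. Take the $L^2_x$ energy estimate of the first equation for each $v$, and integrate it against $\jv^k$. By \eqref{Kb} and \eqref{c2},
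\[
\frac d{dt}\|R_1\|_{k,2}+\frac{\nu_0}{2\eps}\|R_1\|_{k+1,2}\le\frac C\tau\|f\|_{L^2_{x,v}}+\|h\|_{k,2}.
\]
On $L^2_v$ the operator $M^{-1/2}L_MM^{1/2}$ is nonnegative and $M^{-1/2}\CK_MM^{1/2}$ is bounded \cite{Gr}. So the second equation and \eqref{c3} give
\[
\frac d{dt}\|f\|_{L^2_{x,v}}\le\frac C\eps\|R_1\|_{k+1,2}.
\]
The system is solved by iteration along characteristics on short time intervals: the term $\mathbf 1_{|v|>v_0}\CK_MR_1$ is dominated by half of the damping, and all other perturbations of $\sT+\eps^{-1}\nu[M]$ are bounded operators in these norms. The same observation gives uniqueness of $R$.

For $\Lambda$ large, $Y=\|f\|_{L^2_{x,v}}+\Lambda\|R_1\|_{k,2}$ satisfies
\[
Y'+\eps^{-1}\|R_1\|_{k+1,2}\le C_1\tau^{-1}Y+C\|h\|_{k,2}.
\]
Let $p_0=2C_1+1$. Since $\tau/\eps\ge\eps^{-1/2}\ge p$,
\[
(\tau^pY)'+\frac p2\,\tau^{p-1}\big(Y+\|R_1\|_{k+1,2}\big)\le C\tau^p\|h\|_{k,2}.
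\]
We conclude by integrating and using $\|\sqrt Mf\|_{k+1,2}\le C\|f\|_{L^2_{x,v}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}]
{\it Step 1. Construction.}
Write $F=F^a+R$. We look for a fixed point of the map $R\mapsto\widetilde R$ defined by
\[
\sT\widetilde R+\frac1\eps L_M\widetilde R=\frac2\eps Q(F^a-M,R)+\frac1\eps Q(R,R)-\mathcal R,\qquad \widetilde R(-T)=M[U_0]-F^a(-T),
\]
in the norm $\mathbf X(R)=\sum_{|\al|\le2}[(\eps\pa_x)^\al R]_p$. Apply Lemma \ref{kin} to $(\eps\pa_x)^\al\widetilde R$; this is justified by difference quotients. By \eqref{Fa1} and \eqref{c1}, the commutators with $\eps^{-1}L_M$ and the derivatives of the first term on the right are bounded in $\|\cdot\|_{k,2}$ by
\[
\frac C\tau\sum_{|\al|\le2}\Big(\|(\eps\pa_x)^\al\widetilde R\|_{k+1,2}+\|(\eps\pa_x)^\al R\|_{k+1,2}\Big).
\]
With the norm $\sum_{|\al|\le2}\|(\eps\pa_x)^\al\cdot\|_2$, the space $H^2(\T^3)$ is an algebra and embeds in $L^\infty$, both with constant $C\eps^{-3/2}$. Using \eqref{c1}, \eqref{Fa2} and $\tau\ge\eps^{1/2}$, we obtain
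\[
\mathbf X(\widetilde R)\le\frac{C_2}p\big(\mathbf X(\widetilde R)+\mathbf X(R)\big)+C_p\,\eps^{-2-p/2}\mathbf X(R)^2+C_{p,N}\,\eps^{N/4-1},
\]
and the corresponding bound for differences. The constant $C_2$ is independent of $p$ and $N$. Fix $p=\max(p_0,4C_2)$, and then $N$ with $N/4-1\ge p/2+4$. For small $\eps$ the map is a contraction of the ball $\mathbf X(R)\le\eps^{p/2+3}$. Its fixed point satisfies $\|R(t)\|_{k,\infty}\le C\eps^{3/2}$.

{\it Step 2. Positivity and uniqueness.}
Let $F_\pm$ be the positive and negative parts of $F$. Then
\[
\eps\sT F_-\le2Q^+(F_+,F_-)-\nu[F_+]F_-+\nu[F_-]F_- .
\]
Multiply by $\jv^2$ and integrate. By conservation of energy in a collision, the first two terms on the right give $\iiint|v-v_*|\langle v_*\rangle^2F_+(v_*)F_-(v)\,dv_*dvdx$. Hence
\[
\eps\frac d{dt}\|F_-\|_{2,1}\le C\|F\|_{3,\infty}\|F_-\|_{2,1},
\]
and so $F\ge0$. The same cancellation, which goes back to Di Blasio \cite{DB}, gives
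\[
\eps\frac d{dt}\|F-F'\|_{2,1}\le C\|F+F'\|_{3,\infty}\|F-F'\|_{2,1}
\]
for two nonnegative solutions $F,F'$. This proves uniqueness.

{\it Step 3. The error bounds.}
By Step 1, \eqref{Fa1} and \eqref{Ue},
\begin{equation}\label{fin}
\|F(t)-M[U^a(t)]\|_{k,\infty}\le C\eps^{1-\eta}\tau^{-5/4}\le C\eps^{3/8-\eta}.
\end{equation}
Together with \eqref{Ua2}, this gives \eqref{rate1}, \eqref{win} and the upper bound in \eqref{rate2}. For the lower bound, note that $Z(0,\cdot)$ is smooth, so $Z(0,z_0)\ne(z_0/a)^{1/3}$ for some $z_0\in(0,1]$. At the point $(t,z,y)=(0,\eps^{3/4}z_0,0)$, the bound $|\Xi-\zeta|\le Cd^2$ gives
\[
U^{\rm in}-U=\eps^{1/4}\big(Z(0,z_0)-(z_0/a)^{1/3}\big)r+O(\eps^{1/2}).
\]
A state is a smooth function of the mass, momentum and energy of its Maxwellian. Since $3/8-\eta>1/4$, the lower bound follows from \eqref{win}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr2}]
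Apply Proposition \ref{it} to $\CN=\CE+\eps\mathcal P_2$, with $w_0=0$, $g_*=0$ and exponent $b+1$. Then $U^\eps(-T)=U_0$, and \eqref{dU} holds with constants independent of $b$ for small $\eps$. In the original variables, \eqref{NS} reads
\[
\CE(V)=\eps\sum B_{ij}(V)\pa_i\pa_jV+\eps\,\mathsf b(V)(\na V^\sharp,\na V^\sharp),
\]
with $\mathsf b$ bilinear. Its local smooth solution continues as long as $W=V-U^\eps$ satisfies $\|W\|_{H^4}\le\eps$. On such an interval,
\[
\pa_tW+\sum A_j(V)\pa_jW-\eps\sum B_{ij}(V)\pa_i\pa_jW
=\frac{E_0W+\eps E_1\na W^\sharp}\tau+\eps\,\mathsf b(V)(\na W^\sharp,\na W^\sharp)-\CN(U^\eps).
\]
By \eqref{dU}, the matrices $E_0,E_1$ are functions of $(t,x,W)$ that are bounded together with their derivatives $\eps\pa_x$ and $\pa_W$. Also $|\na_{t,x}V|\le C/\tau$. Let
\[
Y^2=\sum_{|\al|\le4}\int S(V)(\eps\pa_x)^\al W\cdot(\eps\pa_x)^\al W\,dx .
\]
We use the usual energy estimate, with Moser's inequalities in the variable $x/\eps$. Derivatives of order five occur only on $W^\sharp$, and they are absorbed by the dissipation as in Lemma \ref{l2}. The result is $Y'\le C\tau^{-1}Y+C\eps^b$, with $C$ independent of $b$ for small $\eps$. Hence $Y\le C\eps^{b-C}$, and for large $b$ we get $\|W\|_{H^4}\le C\eps^{-4}Y\le\eps/2$. By continuity this bound holds up to $t=K\eps^{1/2}$. Thus $|V-U^a|\le C\eps^{1-\eta}\tau^{-5/4}$, and we conclude as after \eqref{fin}.
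\end{proof}

\section{Appendix}

The first lemma collects standard estimates on the collision operator.

\begin{lemma}\label{coll}
Write $|g|_k=\int\jv^k|g|\,dv$. For $k\ge1$,
\begin{equation}\label{c1}
|Q^+(f,g)|_k+|f\nu[g]|_k\le C_k\big(|f|_{k+1}|g|_k+|f|_k|g|_{k+1}\big).
\end{equation}
Let $\overline\CK$ be as in \eqref{Kb} and $\nu_0>0$. If $k$ is large and $v_0\ge v_0(k)$, then
\begin{gather}
|\mathbf 1_{|v|>v_0}\overline\CK g|_k\le\tfrac12\nu_0|g|_{k+1},\label{c2}\\
\|\mathbf 1_{|v|\le v_0}\overline\CK g\|_{L^2_v}\le C|g|_1 .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
We use the weak form $\int Q^+(f,g)\varphi\,dv=\iiint|v-v_*|f(v)g(v_*)\varphi(v')\,d\sigma dv_*dv$. Together with $\langle v'\rangle\le\jv\langle v_*\rangle$, it gives \eqref{c1}. It also bounds the left side of \eqref{c2} by $\int|g|\Theta_{v_0}dv$, where
\[
\Theta_{v_0}(v)=\iint|v-v_*|\overline M(v_*)\big(2\langle v'\rangle^k\mathbf 1_{|v'|>v_0}+\langle v_*\rangle^k\mathbf 1_{|v_*|>v_0}\big)\,d\sigma dv_* .
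\]
For fixed $v_*$, the law of $|v'|^2/|v|^2$ tends to the uniform law on $[0,1]$ as $|v|\to\infty$. By dominated convergence,
\[
\jv^{-k-1}\Theta_0(v)\to\frac{4|\overline M|_0}{k+2},
\]
which is less than $\nu_0/2$ for large $k$. Moreover $\Theta_{v_0}\le\Theta_0$, and $\Theta_{v_0}\to0$ locally uniformly as $v_0\to\infty$. This proves \eqref{c2}.

Finally, Carleman's representation
\[
Q^+(g,\overline M)(v)=\frac1\pi\int_{\R^3}\frac{g(v+p)}{|p|}\int_{p^\perp}\overline M(v+p')\,dp'dp
\]
gives $|Q^+(g,\overline M)|\le C|g|*|v|^{-1}$. Since $|v|^{-1}$ is square integrable on balls of radius $v_0$, uniformly in the center, \eqref{c3} follows.
\end{proof}

The next lemma rests on the spectral gap in spaces with polynomial weights.

\begin{lemma}\label{gap}
Let $M=M[V]$ and $k>2$. There are $C,\lambda>0$, locally uniform in $V$, such that
\[
|e^{-sL_M}g|_k\le Ce^{-\lambda s}|g|_k,\qquad s\ge0,
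\]
for all microscopic $g$. On the microscopic subspace of $\CY$, the operators $L_M^{-1}$ and $e^{-sL_M}$ depend smoothly on $V$, and all $V$-derivatives of $e^{-sL_M}$ decay faster than any power of $s$.
\end{lemma}

\begin{proof}
For the standard Maxwellian, the decay estimate is the spatially homogeneous case of \cite[Theorem 4.2]{GMM}. The general case follows by translating and dilating $v$ and rescaling $s$. Thus $L_M^{-1}=\int_0^\infty e^{-sL_M}ds$ is bounded for each norm $|\cdot|_k$. The microscopic subspace does not depend on $V$. By \eqref{c1}, $L_M$ is a smooth function of $V$ with values in the operators that lose one power of $\jv$. The remaining assertions follow by iterating the resolvent identity and Duhamel's formula.
\end{proof}

We close with three-dimensional examples, obtained by solving Alinhac's blow-up system \cite{Al1} in the analytic class.

\begin{lemma}\label{ex}
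There exist Euler flows on $\T^3$ with a nondegenerate first shock.
\end{lemma}

\begin{proof}
Let $\lambda(V,\bn)$ be the largest eigenvalue of $A_\bn(V)$, and let $\ell(V,\bn)$ be an analytic left eigenvector. By genuine nonlinearity and Galilean invariance, there is an analytic curve $\bU^0(\xi)$ with $\lambda(\bU^0,e_1)=-\xi$ and $(A_1(\bU^0)+\xi)\bU^0_\xi=0$. Let $P$ be the projection onto the range of $A_1(\bU^0(0))$ along its kernel. For a parameter $\vartheta$, put
\[
\bn=(1,-\vartheta\na_y\phi),\qquad H=\bU_t+\vartheta A'(\bU)\cdot\na_y\bU,
\]
and consider the six equations
\begin{equation}\label{CK}
\phi_t=\lambda(\bU,\bn),\qquad \ell(\bU,\bn)\cdot H=0,\qquad P\big[\phi_\xi H+(A_\bn-\lambda)\bU_\xi\big]=0 .
\end{equation}
For $\vartheta=0$ they are solved by $\bU^0$ and $\phi^0=\xi^3+(|y|^2-t)\xi$. The hyperplane $t+\xi=0$ is noncharacteristic at the origin, since the symbol there is the invertible map $(\dot\phi,\dot U)\mapsto(\dot\phi,\ell\cdot\dot U,A_1\dot U)$. The Cauchy-Kovalevskaya theorem gives solutions with the same Cauchy data for small $\vartheta$, defined on a fixed neighborhood of the origin and analytic in $\vartheta$.

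The map $(t,\xi,y)\mapsto(\phi^0_\xi,\na_{\xi,y}\phi^0_\xi)$ has a nondegenerate zero at the origin. This zero and the strict inequalities in Definition \ref{def} persist for small $\vartheta>0$. The bracket in \eqref{CK} is annihilated by $P$ and by $\ell$, so it vanishes. With $y/\vartheta$ as the physical variable, and after a translation, we obtain a local Euler flow $U_{\rm loc}$ for $t\le0$ with the required singularity at the origin.

To make it global, take a small $\varrho>0$ and smooth states on $\T^3$ that agree with $U_{\rm loc}(0,\cdot)$ for $\varrho\le|x|\le3\varrho$. Solve \eqref{Eu} backward from these data on a short interval $[-T,0]$. By finite speed of propagation, this solution agrees with $U_{\rm loc}$ near $|x|=2\varrho$. Define $U$ to be this solution for $|x|\ge2\varrho$, and $U_{\rm loc}$ for $|x|\le2\varrho$.
\end{proof}

\end{document}
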